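\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\SP}{\mathbb{S}^2}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Minimisers and the nematic branch of the three-dimensional Onsager model for liquid crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the local and global minimisers of the Onsager free-energy functional with Onsager's original kernel $|p\times q|$ at every temperature. All of them are axially symmetric, which answers a question of Ball for this kernel. At each temperature there is, up to rotation, at most one anisotropic local minimiser, and the global minimiser undergoes exactly one phase transition, which is of first order. We also continue Vollmer's transcritical bifurcation globally on its prolate side: the branch is an analytic curve with exactly one turning point, and it contains every prolate critical point.

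\medskip\noindent\textbf{Keywords:} Onsager functional, isotropic-nematic phase transition, axial symmetry, uniqueness of minimisers, global bifurcation.
\end{abstract}

\section{Introduction}

A fluid of long rods acquires orientational order when it is cooled or concentrated. In Onsager's theory of this phenomenon \cite{Onsager}, the state of the fluid is a probability density $\rho$ on $\SP$, with free energy
\begin{equation}\label{eq:F}
\mathcal F(\rho)=k_B\tau\int_{\SP}\rho\ln\rho\,dp+\frac12\int_{\SP}\int_{\SP}k(p,q)\rho(p)\rho(q)\,dp\,dq .
\end{equation}
Here $\tau>0$ is the temperature, and the excluded volume of two rods is described by the Onsager kernel
\[
k(p,q)=|p\times q|=\sqrt{1-(p\cdot q)^2}.
\]
The isotropic state $\rho_{\rm iso}=\frac1{4\pi}$ is a critical point for every $\tau$.

If $k$ is replaced by the Maier--Saupe kernel $\frac13-(p\cdot q)^2$, the Euler--Lagrange equation becomes finite-dimensional. Its solutions were classified by Fatkullin and Slastikov \cite{FS} and by Liu, Zhang and Zhang \cite{LZZ}, and all are axially symmetric.

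The Onsager kernel admits no such reduction. Kayser and Ravech\'e \cite{KR} computed axially symmetric solutions numerically. Vollmer \cite{Vollmer} found all bifurcation points on the isotropic branch. She proved that the first one, at
\[
\tau_\star=\frac{\pi}{32k_B},
\]
is transcritical, and that the solutions close to it are uniaxial. Ball \cite{Ball} showed that critical points without axial symmetry exist at low temperatures. He left open whether local or global minimisers must be axially symmetric. The numerical study of Yin, Zhang and Zhang \cite{YZZ} exhibits many more non-axisymmetric critical points. Shalova and Schlichting \cite{SS} proved that the isotropic state loses global minimality discontinuously, at a temperature above $\tau_\star$. On the circle, by contrast, the transition is continuous, as Mun and Rosenzweig \cite{MR} have recently shown.

Because of this discontinuity, the nematic minimisers on $\SP$ lie outside the reach of local bifurcation theory. Our aim is to determine them.

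\begin{defi}
A density $\rho$ of finite energy is a \emph{local minimiser} if $\mathcal F(\rho)\le\mathcal F(\tilde\rho)$ for all densities $\tilde\rho$ with $\|\tilde\rho-\rho\|_\infty$ sufficiently small. A critical point is \emph{prolate} with axis $e\in\SP$ if it is a non-constant, non-decreasing function of $(p\cdot e)^2$. Its \emph{order parameter} is $\int P_2(p\cdot e)\rho\,dp$, where $P_l$ denotes the Legendre polynomial of degree $l$.
\end{defi}

\begin{thm}[Minimisers of the Onsager free-energy functional]\label{thm:min}
There are temperatures $\tau_\star<\tau_c<\tau_+<\frac{12}{7}\tau_\star$ and a real-analytic family $\rho^N_\tau$, $0<\tau<\tau_+$, of prolate critical points with the following properties.
\begin{enumerate}
\item[(a)] The local minimisers of $\mathcal F$ are exactly $\rho_{\rm iso}$, if $\tau>\tau_\star$, and the rotations of $\rho^N_\tau$, if $\tau<\tau_+$. In particular, every local minimiser is axially symmetric.
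\item[(b)] The global minimisers of $\mathcal F$ are exactly $\rho_{\rm iso}$, if $\tau\ge\tau_c$, and the rotations of $\rho^N_\tau$, if $\tau\le\tau_c$.
\item[(c)] The order parameter of $\rho^N_\tau$ is positive and strictly decreasing in $\tau$.
\end{enumerate}
\end{thm}

The second theorem connects these minimisers with the bifurcation found in \cite{Vollmer}.

\begin{thm}[Global structure of the prolate branch]\label{thm:branch}
The pairs $(\rho,\tau)$, where $\rho$ is a prolate critical point with a given axis, form a single real-analytic curve. It issues from $(\rho_{\rm iso},\tau_\star)$ and has exactly one turning point, which is non-degenerate and lies at $\tau_+$. Beyond this point the curve is the family $\rho^N_\tau$. Thus, up to rotation, there is no prolate critical point for $\tau>\tau_+$, there are exactly two for $\tau_\star<\tau<\tau_+$, and there is exactly one for $\tau=\tau_+$ and for $\tau\le\tau_\star$.
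\end{thm}

The proof has two main parts. We first show that a non-negative second variation forces axial symmetry. The special feature of the kernel used here is that $k^2$ is a quadratic polynomial in $p\cdot q$. We then show that the third variation has the same sign at every degenerate prolate critical point, so that the branch can turn only once.

\begin{rem}
Several ingredients have earlier sources. The comparison of a solution with its mirror image, using convexity and a bound on the Morse index, follows an idea of Pacella and Weth \cite{PW}. Writing a kernel as a squared Hilbert space distance goes back to Schoenberg \cite{Schoenberg}. The rearrangement in Section~\ref{sec:axial} is a polarisation \cite{BS}; it takes the place of the exchange of two coordinates in Ball's treatment of the Maier--Saupe kernel \cite{Ball}. We also use elementary facts about total positivity \cite{Karlin}.
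\end{rem}

Section~\ref{sec:setting} fixes the notation, and axial symmetry is proved in Section~\ref{sec:sym}. Section~\ref{sec:prolate} treats prolate critical points, and Section~\ref{sec:fold} the degenerate ones among them. Both theorems are deduced in Section~\ref{sec:global}, and Section~\ref{sec:concl} concludes. Three computational lemmas are proved in the appendices.

\section{The Euler--Lagrange equation and the second variation}\label{sec:setting}

From now on, densities and unmarked integrals refer to $d\sigma=dp/4\pi$, so that the isotropic state is $\rho=1$. We set
\[
b=\frac{\tau_\star}{\tau},\qquad
\K\mu(p)=\int\Big(8-\frac{32}{\pi}k(p,q)\Big)\mu(q)\,d\sigma(q),\qquad
\E(\mu)=\int\mu\,\K\mu .
\]
Up to an additive constant, $\mathcal F/k_B\tau$ equals $F_b(\rho)=\int\rho\ln\rho-\frac b2\E(\rho)$.

By the eigenvalue formula of \cite{Vollmer}, $\K$ multiplies spherical harmonics of degree $l$ by a number $r_l$. It vanishes if $l=0$ or $l$ is odd, and
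\begin{equation}\label{eq:r}
r_2=1,\qquad r_{l+2}=\frac{(l-1)(l+1)}{(l+2)(l+4)}\,r_l\quad(l=2,4,\dots).
\end{equation}
Hence $\E\ge0$, and $\E(\mu)>0$ if $\mu\ne0$ has mean zero and is invariant under $p\mapsto-p$. Since $r_l=O(l^{-3})$, the operator $\K$ is compact and smoothing. We shall also use the binomial series
\begin{equation}\label{eq:series}
k(p,q)=1-\sum_{j\ge1}a_j(p\cdot q)^{2j},\qquad a_j>0,\quad \sum_j a_j=1 .
\end{equation}

The following facts are in \cite[Section 2]{Ball}. A global minimiser exists, every local minimiser is a critical point, and the critical points are the smooth positive densities satisfying
\begin{equation}\label{eq:EL}
u:=\ln\rho=b\K\rho+\text{const}.
\end{equation}
In particular they are invariant under $p\mapsto-p$. We write $\av h=\int h\rho$.

If $\rho$ is critical and $z$ is uniformly small with mean zero, then
\begin{equation}\label{eq:Taylor}
F_b(\rho+z)-F_b(\rho)=\frac12 I(z)-\frac16\int\frac{z^3}{\rho^2}+O\Big(\int z^4\Big),\qquad
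I(z):=\int\frac{z^2}{\rho}-b\,\E(z).
\end{equation}
We call a critical point \emph{stable} if $I(z)\ge0$ for all bounded $z$ of mean zero. Local minimisers are stable. By \eqref{eq:Taylor} and $\int P_2(p_3)^3\neq0$, the isotropic state is a local minimiser if and only if $b<1$.

\section{Axial symmetry of stable critical points}\label{sec:sym}

In this section $\rho$ is a stable critical point. We choose coordinates in which $\av{p\otimes p}$ is diagonal, with entries $m_1\le m_2\le m_3$. We first obtain three planes of symmetry, and then show that $m_1=m_2$.

\subsection{Reflection symmetry}

\begin{prop}\label{prop:reflect}
The density $\rho$ is even in each of $p_1,p_2,p_3$.
\end{prop}

\begin{proof}
Let $R$ be the reflection in a coordinate plane; in this proof, ``even'' and ``odd'' refer to $R$. Put
\[
\mu=\rho-\rho\circ R,\qquad \bar\rho=\tfrac12(\rho+\rho\circ R),\qquad h=u-u\circ R=b\K\mu .
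\]
The choice of coordinates gives $\int p\otimes p\,\mu=0$. Since $\mu/\bar\rho=2\tanh(h/2)$, we have $\mu^2/\bar\rho\le\mu h$.

Let $\chi$ be bounded and even. Choose a constant $c$ with $\int(\chi-c)\mu^2/\bar\rho=0$, and set $\nu=(\chi-c)\mu$. The function
\[
z=\frac{\nu\rho}{\bar\rho}=\nu+\frac{\nu\mu}{2\bar\rho}
\]
has mean zero and odd part $\nu$. Odd and even functions are orthogonal for $\E$, so stability gives
\[
b\,\E(\nu)\le b\,\E(z)\le\int\frac{z^2}{\rho}=\int\frac{\nu^2}{\bar\rho}\le b\int(\chi-c)^2\mu\,\K\mu .
\]
After symmetrising in $p$ and $q$, this reads
\begin{equation}\label{eq:chi}
\iint k(p,q)\big(\chi(p)-\chi(q)\big)^2\mu(p)\mu(q)\le0 .
\end{equation}

Now let $d(p)=\frac12k(p,Rp)$ and
\[
N(p,q)=k(p,q)+k(p,Rq)-2\sqrt{d(p)d(q)} .
\]
By \eqref{eq:series} and the multinomial theorem, $N(p,q)=2-\sum_{i\ge0}\chi_i(p)\chi_i(q)$, where $\chi_0=\sqrt{2d}$ and the other $\chi_i$ are multiples of even monomials. As $N(p,p)=0$, it follows that
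\[
N(p,q)=\frac12\sum_i\big(\chi_i(p)-\chi_i(q)\big)^2 .
\]
Summing \eqref{eq:chi} over the $\chi_i$, we obtain
\[
0\ge\iint k(p,q)^2\mu(p)\mu(q)+\iint k(p,q)k(p,Rq)\mu(p)\mu(q)+\frac{\pi}{16}\,\E(\sqrt d\,\mu).
\]
The first integral equals $-|\int p\otimes p\,\mu|^2=0$. The second vanishes because its integrand is odd in $q$. Hence $\E(\sqrt d\,\mu)=0$, and so $\sqrt d\,\mu=0$. Since $d>0$ almost everywhere, $\mu=0$.
\end{proof}

\subsection{Exclusion of biaxial and oblate states}\label{sec:axial}

\begin{prop}\label{prop:axial}
Every stable critical point is isotropic or prolate.
\end{prop}

\begin{proof}
Let $O$ be the open positive octant of $\SP$. For $i<j$, let $H_{ij}$ be the space of bounded functions that are odd in $p_i$ and in $p_j$, and even in the third coordinate. By \eqref{eq:series}, $\K$ acts on $H_{ij}$ through a strictly positive kernel on $O\times O$.

Let $L_{ij}=p_i\partial_j-p_j\partial_i$. By Proposition~\ref{prop:reflect}, $z=L_{ij}\rho$ belongs to $H_{ij}$. By \eqref{eq:EL} it satisfies $z=b\rho\K z$, so $I(z)=0$. If $z$ changed sign in $O$, the element of $H_{ij}$ equal to $|z|$ on $O$ would have $I<0$. Hence $z$ has one sign in $O$, and by its equation it either vanishes identically or has no zero there. Since $\int p_ip_jL_{ij}\rho=m_j-m_i$,
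\begin{equation}\label{eq:alt}
L_{ij}\rho\equiv0\ \text{ if }m_i=m_j,\qquad L_{ij}\rho>0\text{ in }O\ \text{ if }m_i<m_j .
\end{equation}
If $m_1=m_2$, the proposition follows from \eqref{eq:alt}.

Suppose that $m_1<m_2$. Write $p=(\sin\theta\sin\varphi,\sin\theta\cos\varphi,\cos\theta)$. For a function $z$ on $O$ and $0<\varphi<\pi/4$, put
\[
z^+=z(\theta,\varphi),\qquad z^-=z(\theta,\tfrac\pi2-\varphi),\qquad s=z^++z^-,\qquad \delta=z^+-z^- .
\]
By \eqref{eq:alt}, $\rho^+>\rho^-$.

Up to a positive factor, the kernel of $\K$ on $H_{23}$ is $G(\varphi-\varphi')+G(\varphi+\varphi')$, where
\[
G(t)=\sum_j a_j\big[(\cos\theta\cos\theta'+\sin\theta\sin\theta'\cos t)^{2j}-(\cos\theta\cos\theta'-\sin\theta\sin\theta'\cos t)^{2j}\big].
\]
This is an odd power series in $\cos t$ with positive coefficients. Thus $G$ is even, strictly decreasing on $[0,\pi]$, and satisfies $G(\pi-t)=-G(t)$. Set
\[
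G_1=G(\varphi-\varphi'),\quad G_2=G(\varphi+\varphi'),\quad G_3=G(\tfrac\pi2-\varphi-\varphi'),\quad G_4=G(\tfrac\pi2+\varphi-\varphi').
\]
For $z\in H_{23}$, the energy $\E(z)$ is a fixed positive multiple of
\begin{equation}\label{eq:four}
\iint_{\varphi,\varphi'<\pi/4}\big[(G_1+G_3)ss'+(G_1-G_3)\delta\delta'+(G_2-G_4)s\delta'+(G_2+G_4)\delta s'\big],
\end{equation}
where primes denote evaluation at $(\theta',\varphi')$. On this domain $G_1>G_3>0$ and $G_2>|G_4|$, so all four coefficients are positive.

Let $z\in H_{23}$ be obtained from $L_{13}\rho$ by exchanging $p_1$ and $p_2$. It is positive in $O$, because $m_1<m_3$. Write $z^+=\sqrt{\rho^-}\,y_1$ and $z^-=\sqrt{\rho^+}\,y_2$, and define $z_*\in H_{23}$ by
\[
z_*^+=\sqrt{\rho^+}\max(y_1,y_2),\qquad z_*^-=\sqrt{\rho^-}\min(y_1,y_2).
\]
Then $\int z_*^2/\rho=\int(L_{13}\rho)^2/\rho$. Moreover $s_*\ge s>0$, $\delta_*\ge|\delta|$ and $s_*+\delta_*>s+\delta$. By \eqref{eq:four}, $\E(z_*)>\E(z)=\E(L_{13}\rho)$. Therefore $I(z_*)<I(L_{13}\rho)=0$, contradicting stability.
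\end{proof}

\section{Prolate critical points}\label{sec:prolate}

We now study prolate critical points with axis $e_3$, without assuming stability. We reduce the problem to an interval, derive some positivity properties, and prove uniqueness for $b\ge1$.

\subsection{Reduction to one variable}

We use the variable $x=p_3^2\in[0,1]$, so that $d\sigma=dx/(2\sqrt x)$. A function of $x$ is smooth on $\SP$ if and only if it is smooth on $[0,1]$. A prime now denotes $d/dx$, and $\psi_n$ denotes the $n$-th Taylor coefficient of $\psi$ at $0$.

Let $\C$ be the cone of smooth functions on $[0,1]$ with $\psi^{(n)}\ge0$ for all $n\ge0$. By Bernstein's theorem \cite[Chapter IV]{Widder}, these are the smooth functions which are sums of power series in $x$ with non-negative coefficients.

Define
\[
w=2x(1-x),\qquad D\psi=(3x-1)\psi-w\psi',\qquad\text{so that}\quad \int h\,D\psi=\int w\,h'\psi .
\]
Every smooth $\mu$ of mean zero is $D\Pi$ for a unique smooth $\Pi=D^{-1}\mu$, and
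\begin{equation}\label{eq:Dinv}
\Pi(x)=\frac{1}{\sqrt x\,(1-x)}\int_x^1\mu\,d\sigma,\qquad
\mu_j=(2j+1)(\Pi_{j-1}-\Pi_j),\quad \Pi_{-1}:=0 .
\end{equation}
The map $D^{-1}$ is bounded in the supremum norm. If $\mu\in\C-\C$, then $\Pi=\sum\Pi_nx^n$ with $\Pi_n=\sum_{j>n}\mu_j/(2j+1)$.

Let $A$ and $B$ be independent random variables with laws $\mathrm{Beta}(\frac32,\frac32)$ and $\mathrm{Beta}(\frac12,\frac32)$. Put
\[
Y_x=1-B(1-x),\qquad \Pp\psi(x)=\Ex\,\psi(AY_x),\qquad \B\psi=(\K D\psi)',
\]
\[
\alpha_i=4^{-i}\binom{2i}{i},\qquad \gamma_i=(2i+1)\alpha_i=\sum_{m\le i}\alpha_m,\qquad C_j=\Ex A^j=\frac{4\alpha_{j+1}}{j+2}.
\]
The next lemma is proved in Appendix~\ref{app:op}.

\begin{lem}\label{lem:op}
\begin{enumerate}
\item[(a)] We have $(\K\psi)'=\Pp\psi'$ for smooth $\psi$. Moreover,
\[
(\K x^{j+1})'=C_j\sum_{i=0}^j\alpha_i\gamma_{j-i}\,x^i,\qquad
\B x^j=C_j\sum_{i=0}^j(2i+3)\alpha_i\alpha_{j-i}\,x^i .
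\]
\item[(b)] Let $h>0$ and $\psi$ be continuous, and let $\Q_h\psi=\Pp(h\psi)/\Pp h$. Then $\Q_h^n\psi$ converges uniformly to a constant. If $\psi$ is non-decreasing, so is $\Q_h\psi$.
\item[(c)] The operator $\B$ extends boundedly to $C[0,1]$, and $\B\psi>0$ on $[0,1]$ if $0\le\psi\not\equiv0$. If $\psi\ge0$ vanishes on $[0,y]$, then $\B\psi$ is non-decreasing on $[0,y]$. If $\psi\ge0$ vanishes on $[y,1]$, then $\B\psi$ is non-increasing on $[y,1]$.
\end{enumerate}
\end{lem}

In particular, $\B$ maps $\C$ into itself.

\subsection{Positivity properties}

For a prolate critical point $\rho$ we set
\[
v=u',\qquad \Lambda=D^{-1}(\rho-1),\qquad g=\frac{D\rho}{\rho}=3x-1-wv,\qquad \Omega=g-b\K(\rho g).
\]
Differentiating \eqref{eq:EL} gives
\begin{equation}\label{eq:v}
v=b\,\Pp(\rho v)=b\,\B\Lambda ,
\end{equation}
so $v>0$ on $[0,1]$.

\begin{lem}\label{lem:pos}
The functions $v$, $\rho$ and $\Lambda$ belong to $\C$ and have positive coefficients. The sequence $c_i=v_i/\alpha_i$ is decreasing. Moreover $v'<v^2$, $g''>0$ and $\Omega''>0$ on $[0,1]$.
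\end{lem}

\begin{proof}
Let $n\ge1$ and suppose that $v,\dots,v^{(n-1)}\ge0$. Then $\rho^{(n+1)}\ge\rho v^{(n)}$. If $m=\min v^{(n)}/v$ were negative, \eqref{eq:v} would give
\[
v^{(n)}(x)=b\,\Ex\big[(AB)^n\rho^{(n+1)}(AY_x)\big]\ge mb\,\Ex\big[(AB)^n(\rho v)(AY_x)\big]>m\,v(x)
\]
for every $x$, which is absurd. By induction $v\in\C$. Hence $\rho\in\C$ with $\rho_j\ge\rho_0v_0^j/j!>0$, and the claim for $\Lambda$ follows from \eqref{eq:Dinv}. Lemma~\ref{lem:op}(a) gives
\begin{equation}\label{eq:c}
c_i=b\sum_{j>i}\rho_jC_{j-1}\gamma_{j-1-i}>0,\qquad
c_{i-1}-c_i=b\sum_{j\ge i}\rho_jC_{j-1}\alpha_{j-i}>0 .
\end{equation}

The coefficients of $2(1-x)v'-v$ are $\gamma_i(c_{i+1}-c_i)<0$, so $\sqrt{1-x}\,v$ is decreasing. Since $v$ is increasing and $1-AY_x\ge B(1-x)$, it follows that $v(AY_x)\le v(x)/\sqrt B$. With $M=\max v'/v^2$ we obtain
\[
v'(x)=b\,\Ex\big[AB\rho''(AY_x)\big]\le(1+M)\,v(x)\,b\,\Ex\big[\sqrt B\,\rho'(AY_x)\big]\le(1+M)\,v(x)^2\,\Ex\sqrt B .
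\]
The last step is Chebyshev's inequality, as $\rho'(AY_x)$ is non-increasing in $B$. Since $\Ex\sqrt B<\sqrt{\Ex B}=\frac12$, we conclude that $M<1$.

Finally, $\Omega'=g'-b\B\rho$. For $i\ge1$, using $C_j\le C_{j-1}$ and \eqref{eq:c},
\[
(g')_i=2(i+1)(v_{i-1}-v_i)>2(i+1)\alpha_{i-1}(c_{i-1}-c_i)>(2i+3)\alpha_i(c_{i-1}-c_i)\ge(b\B\rho)_i .
\]
Thus $g''>0$ and $\Omega''>0$.
\end{proof}

On the functions $f(x)$ in $L^2(\rho\,d\sigma)$ with $\av f=0$, define
\[
Tf=b\K(\rho f)-\av{b\K(\rho f)},\qquad\text{so that}\quad I(\rho f)=\av{f^2}-\av{f\,Tf}.
\]
The operator $T$ is compact, self-adjoint and positive, and its eigenfunctions are smooth. Let $\lambda(\rho)$ be its largest eigenvalue.

\begin{lem}\label{lem:cone}
If $\av f=0$ and $0\ne f'\in\C$, then $D^{-1}(\rho f)$ lies in $\C$ and has positive coefficients, and $(Tf)'\in\C$. The eigenvalue $\lambda(\rho)$ has an eigenfunction with $f'\in\C$.
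\end{lem}

\begin{proof}
For the first claim it suffices to consider $f=x^i-\av{x^i}$ with $i\ge1$. The numbers $\pi_j=\rho_j/(2j+1)$ form a probability distribution on the non-negative integers. The corresponding distribution for the density $x^i\rho/\av{x^i}$ is obtained by weighting $\pi_j$ with the increasing factor $(2j+1)/(2j+2i+1)$, normalising, and shifting by $i$. Its tails are therefore strictly larger. By \eqref{eq:Dinv}, $\Pi=D^{-1}(\rho f)$ has positive coefficients, and $(Tf)'=b\B\Pi\in\C$.

The functions $\lambda(\rho)^{-n}T^n(x^i-\av{x^i})$ converge in $L^2$ to the projection of $x^i-\av{x^i}$ onto the top eigenspace. Since polynomials are dense, this projection is non-zero for some $i$. The signs of the derivatives pass to the limit in the sense of distributions.
\end{proof}

\subsection{A quadratic identity and uniqueness at low temperatures}

Let $S(\mu)=\int P_2(p_3)\mu=\frac12\int w\mu'$, and note that $S(\K\mu)=S(\mu)$. For smooth $\mu,\eta$ of mean zero, put
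\[
\V(\mu,\eta)=\frac14\int w\big[\mu(\K\eta)'+\eta(\K\mu)'\big].
\]
Integrating $\rho'=b\rho(\K\rho)'$ against $w$ yields
\begin{equation}\label{eq:virial}
\V(\rho-1,\rho-1)=(b^{-1}-1)\,S(\rho).
\end{equation}
The following bounds are proved in Appendix~\ref{app:V}.

\begin{lem}\label{lem:V}
Let $\Pi\in\C$ and $\mu=D\Pi$. Then $S(\mu)\ge0$ and
\begin{enumerate}
\item[(a)] $\V(\mu,\mu)\le\frac57S(\mu)^2$;
\item[(b)] if $\Pi(0)=0$, then $\V(\mu,\mu)\le-\frac1{14}S(\mu)^2$;
\item[(c)] if $\V(\mu,\mu)>0$, then $\B\Pi(0)\ge\frac58\cdot\frac{15}{2}S(\mu)$.
\end{enumerate}
\end{lem}

As $0<S(\rho)<1$, part (a) and \eqref{eq:virial} show that prolate critical points exist only for $b>\frac7{12}$.

\begin{prop}\label{prop:unique}
For $b\ge1$ there is at most one prolate critical point with axis $e_3$.
\end{prop}

\begin{proof}
Suppose that there are two. We first produce an ordered pair. For continuous $v$, let $\rho_v$ be the density with $(\ln\rho_v)'=v$. By \eqref{eq:Dinv} and Lemma~\ref{lem:op}(c), the map $v\mapsto b\B D^{-1}(\rho_v-1)$ preserves the pointwise order. Its iterates, started at the maximum of two fixed points, therefore increase. They are bounded, because after one step $\ln\rho_v$ has oscillation at most $32b/\pi$. Their limit gives a solution of \eqref{eq:EL} whose function $v$ dominates both fixed points. Hence there are distinct prolate critical points $\rho,\bar\rho$ with $v\le\bar v$. In particular, $\bar\rho/\rho$ is non-decreasing and $S(\bar\rho)>S(\rho)$.

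By Lemma~\ref{lem:op}(b), the map
\[
\psi\mapsto b\,\Pp(\bar\rho\psi)=v\,\Q_{\rho'}\Big(\frac{\bar\rho}{\rho}\,\frac{\psi}{v}\Big)
\]
preserves the property that $\psi/v$ is positive and non-decreasing. Its iterates started at $v$ are $\bar v\,\Q_{\bar\rho'}^n(v/\bar v)$, which converge to a positive multiple of $\bar v$. Thus $\bar v/v$ is non-decreasing, and $\bar\rho'/\rho'$ is non-decreasing and not constant. Consequently
\[
\eta=\frac{\bar\rho-1}{S(\bar\rho)}-\frac{\rho-1}{S(\rho)}
\]
is non-zero, and is first non-increasing and then non-decreasing. Being orthogonal to $1$ and $x$, it has the sign pattern $+,-,+$. So $\int h\eta>0$ for every strictly convex $h$.

Since $\int\eta=S(\eta)=0$, integration by parts gives
\[
\int\Omega\eta=-\int wv\eta-b\int w\rho\,(\K\eta)'=-4b\,\V(\rho-1,\eta).
\]
By Lemma~\ref{lem:pos}, $\V(\rho-1,\eta)<0$, and likewise $\V(\bar\rho-1,\eta)<0$. Now \eqref{eq:virial} yields
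\[
(b^{-1}-1)\Big(\frac1{S(\bar\rho)}-\frac1{S(\rho)}\Big)=\frac{\V(\bar\rho-1,\eta)}{S(\bar\rho)}+\frac{\V(\rho-1,\eta)}{S(\rho)}<0 .
\]
For $b\ge1$ the left-hand side is non-negative, a contradiction.
\end{proof}

\section{Degenerate prolate critical points}\label{sec:fold}

Throughout this section, $\rho$ is a prolate critical point for which $1$ is an eigenvalue of $T$. We describe the eigenfunction in Section~\ref{sec:kernel}, and determine the sign of the third variation in Section~\ref{sec:third}.

\subsection{The kernel of the linearised equation}\label{sec:kernel}

Define
\[
\Hh\xi=(g\xi-w\xi')'-b\,\B(\rho\xi).
\]
If $\rho f=D(\rho\xi)$, then $\Hh\xi=(f-Tf)'$. In particular $\Hh1=\Omega'$. The operator $\Hh$ obeys a maximum principle for $\xi'$.

\begin{lem}\label{lem:touch}
Let $\xi$ be smooth, with $\xi\ge0$, $\xi'\le0$ and $(\Hh\xi)'<0$ on $[0,1]$. Then $\xi'<0$ on $[0,1]$.
\end{lem}

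\begin{proof}
Suppose that $\xi'(x_0)=0$, and let $\psi=\rho\,(\xi-\xi(x_0))$. At $x_0$,
\[
(\Hh\xi)'=\Omega''\xi+\big[(g-2w')\xi''-w\xi'''\big]-b(\B\psi)' .
\]
The first term is non-negative. So is the bracket, because $\xi'$ has a maximum at $x_0$; at the endpoints we use that $w=0$ and that $g-2w'$ equals $-5$ at $0$ and $6$ at $1$.

Let $x\le x_0\le y$ with $x<y$, and let $\varepsilon=\max_{[x,y]}|\psi|=O((y-x)^2)$. Up to a uniform error $\varepsilon$, we have $\psi=(\psi-\varepsilon)_+-(-\psi-\varepsilon)_+$. These two functions vanish on $[x,1]$ and on $[0,y]$, respectively. Lemma~\ref{lem:op}(c) gives $\B\psi(y)-\B\psi(x)\le O(\varepsilon)$, so $(\B\psi)'(x_0)\le0$. Hence $(\Hh\xi)'(x_0)\ge0$, a contradiction.
\end{proof}

\begin{prop}\label{prop:kernel}
We have $\lambda(\rho)=1$, and this eigenvalue is simple. The eigenfunction $f$ can be chosen such that $f'\in\C$. Then
\begin{enumerate}
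\item[(a)] $\xi=D^{-1}(\rho f)/\rho$ is positive, non-increasing and not constant;
\item[(b)] $\omega=f'/v$ is positive and non-decreasing.
\end{enumerate}
\end{prop}

\begin{proof}
We compare with $\zeta=\Lambda/\rho>0$. By \eqref{eq:v}, $\Hh\zeta=v/\rho-v$. Hence, by Lemma~\ref{lem:pos},
\[
(\Hh\zeta)'=\frac{v'-v^2}{\rho}-v'<0 .
\]
For each constant $c>0$ we have $D(\rho(\zeta-c))=\rho\,(1-1/\rho-cg)$. The last factor is strictly concave by Lemma~\ref{lem:pos}, so it is positive exactly on an interval. By \eqref{eq:Dinv}, $\zeta-c$ cannot be negative at one point and positive at a later one. Thus $\zeta'\le0$, and Lemma~\ref{lem:touch} gives $\zeta'<0$.

Let $f\neq0$ satisfy $Tf=f$, and choose its sign so that $\xi=D^{-1}(\rho f)/\rho$ has $\xi(1)\ge0$. Then $\Hh\xi=0$. The set of $s\ge0$ for which $(\zeta+s\xi)'<0$ on $[0,1]$ is relatively open and contains $0$. It is closed by Lemma~\ref{lem:touch}, since $(\zeta+s\xi)(1)>0$. Letting $s\to\infty$, we find $\xi'\le0$, and hence $\xi\ge0$. The function $\xi$ is not constant, because $\Hh1\ne0$. Moreover $f'=b\B(\rho\xi)>0$.

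Every eigenfunction for the eigenvalue $1$ thus has $f'(0)\neq0$, so the eigenvalue is simple. Two strictly increasing functions with $\av{\cdot}=0$ cannot be orthogonal. Hence $f$ is a positive multiple of the eigenfunction in Lemma~\ref{lem:cone}. This proves $\lambda(\rho)=1$, $f'\in\C$ and (a).

Finally, $f'=b\Pp(\rho f)'$ can be written as $\omega=\Q_{\rho'}(\omega+f)$. Therefore
\[
\omega=\Q_{\rho'}^n\omega+\sum_{i=1}^n\Q_{\rho'}^if ,
\]
and (b) follows from Lemma~\ref{lem:op}(b) as $n\to\infty$.
\end{proof}

\subsection{The sign of the third variation}\label{sec:third}

With $f$ as in Proposition~\ref{prop:kernel}, we write
\[
\mu=\rho f,\qquad \Pi=D^{-1}\mu=\rho\xi,\qquad \vartheta=\frac{\Pi_0}{\Lambda_0}=\frac{|f_0|\rho_0}{1-\rho_0},\qquad Z=\frac1{\rho_0}>1 .
\]
We need one elementary inequality, which is proved in Appendix~\ref{app:Z}.

\begin{lem}\label{lem:Z}
The number $\displaystyle\beta=\frac{v_0}{3}\Big(1-\frac{1-\rho_0}{\ln Z}\Big)$ is positive, and $2\beta+\rho_0+\rho_1+\rho_2>1$.
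\end{lem}

\begin{lem}\label{lem:compare}
The function $\Pi-\vartheta\Lambda$ belongs to $\C$.
\end{lem}

\begin{proof}
Since $\omega$ is non-decreasing and $\av u>0$,
\[
|f_0|=\av{f-f_0}\ge\omega(0)\av{u-u_0}\ge\omega(0)\ln Z .
\]
Together with \eqref{eq:Dinv}, this gives
\begin{equation}\label{eq:first}
\Pi_1-\vartheta\Lambda_1=\frac{\rho_0v_0}{3}\big(\vartheta+|f_0|-\omega(0)\big)\ge\vartheta\beta>0 .
\end{equation}

Let $\vartheta_*=\inf_n\Pi_n/\Lambda_n\in[0,\vartheta]$, and put $\hat\Pi=\Pi-\vartheta_*\Lambda\in\C$ and $\hat\mu=D\hat\Pi=\mu-\vartheta_*(\rho-1)$. We have
\[
\hat\mu'=\rho\,(f'-\vartheta_*v)+v\mu,\qquad f'-\vartheta_*v=b\B\hat\Pi\in\C .
\]
Hence
\begin{equation}\label{eq:coef}
(n+1)\hat\mu_{n+1}\ge(v\mu)_n=(\rho'f)_n .
\end{equation}

We claim that the infimum is attained. As $(v_i)$ is decreasing, $\rho'=v\rho$ implies $(n+1)\rho_{n+1}\le(v_0+n)\rho_n$. Thus $\liminf_n(\rho')_{n-i}/(\rho')_n\ge1$ for each $i$. By \eqref{eq:coef} and Fatou's lemma,
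\[
\liminf_n\frac{\hat\mu_n}{\rho_n}\ge\sum_{i\ge0} f_i=f(1)>0 .
\]
Summing tails, we get $\liminf_n\hat\Pi_n/\Lambda_n>0$. So $\hat\Pi_N=0$ for some $N$, and $\vartheta_*>0$ by Lemma~\ref{lem:cone}.

Suppose that $N\ge2$. Then $\hat\mu_{N+1}\le0$ by \eqref{eq:Dinv}. On the other hand, summation by parts and \eqref{eq:first} give
\[
(v\hat\mu)_N=\sum_{j<N}\big[(2j+3)v_{N-j-1}-(2j+1)v_{N-j}\big]\hat\Pi_j\ge2v_N\hat\Pi_1\ge2v_N\vartheta_*\beta .
\]
By Lemma~\ref{lem:Z},
\[
(v\mu)_N=(v\hat\mu)_N+\vartheta_*\big(v(\rho-1)\big)_N\ge v_N\vartheta_*\,(2\beta+\rho_0+\rho_1+\rho_2-1)>0 .
\]
This contradicts \eqref{eq:coef}. The case $N=1$ is excluded by \eqref{eq:first}. Hence $N=0$ and $\vartheta_*=\vartheta$.
\end{proof}

\begin{prop}\label{prop:skew}
We have $\av{f^3}<0$.
\end{prop}

\begin{proof}
Let $\Psi=u+e^{-u}$. Since $b\K\mu=f-\int f$ and $\av f=0$, we have $\av{fu}=\int\rho\,b\K\mu=-\int f$. In other words, $\av{f\Psi}=0$. For any constant $\kappa$, the function $h=f^2-\kappa\Psi$ therefore satisfies
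\begin{equation}\label{eq:f3}
\av{f^3}=\int h\,D(\rho\xi)=\int w\rho\,\xi\,h' .
\end{equation}

\emph{Step 1: there is $\kappa\in[0,2\vartheta\omega(0)]$ such that $\int w\rho\,h'\le0$.} Put
\[
V_\rho=\frac{\V(\rho-1,\rho-1)}{S(\rho)^2},\qquad V_\mu=\frac{\V(\mu,\mu)}{S(\mu)^2},\qquad t=\frac{S(\mu)}{S(\rho)},\qquad \theta=\frac{\vartheta}{t}.
\]
As $f'=b(\K\mu)'$ and $\rho\Psi'=(\rho-1)v$,
\begin{equation}\label{eq:hprime}
\int w\rho\,h'=2b\,S(\rho)^2\,(2t^2V_\mu-\kappa V_\rho).
\end{equation}
If $V_\mu\le0$, we take $\kappa=0$. Assume that $V_\mu>0$.

Integrating $\mu'=b\rho(\K\mu)'+b\mu(\K\rho)'$ against $w$ and using \eqref{eq:virial} gives
\[
2\V(\rho-1,\mu)=(b^{-1}-1)S(\mu)=V_\rho\,S(\rho)S(\mu).
\]
By Lemma~\ref{lem:compare}, we may apply Lemma~\ref{lem:V}(b) to $\mu-\vartheta(\rho-1)$. Expanding the quadratic form, we find
\[
V_\mu\le\theta(1-\theta)V_\rho-\tfrac1{14}(1-\theta)^2,\qquad 0<\theta\le1 .
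\]
In particular $V_\rho>0$, while $V_\rho\le\frac57$ by Lemma~\ref{lem:V}(a). Since $10\theta(\frac38-\theta)\le(1-\theta)^2$ for all real $\theta$, it follows that $V_\mu\le\frac58\theta V_\rho$.

Next, $\int w=\frac4{15}$ and $\int wv=2bS(\rho)$ imply $v_0\le\frac{15}2bS(\rho)$. Lemma~\ref{lem:V}(c) then gives $\omega(0)=b\B\Pi(0)/v_0\ge\frac58t$. Thus $\kappa=2t^2V_\mu/V_\rho$ makes \eqref{eq:hprime} vanish and satisfies $\kappa\le\frac54\vartheta t\le2\vartheta\omega(0)$.

\emph{Step 2: the sign of $h'$.} We have
\[
h'=v\,\big(2f\omega-\kappa(1-e^{-u})\big).
\]
Regard $f$ as a function of $u$. Its derivative is $\omega$, so it is increasing and convex. Since $\av f=0<\av u$, Jensen's inequality shows that $f<0$ at $u=0$.

The convex function $f-\vartheta(1-e^{-u})$ vanishes at $x=0$ and is negative at $u=0$. Hence, where $u\le0$,
\[
2f\omega\le2f\omega(0)\le2\vartheta\omega(0)(1-e^{-u})\le\kappa(1-e^{-u}),
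\]
that is, $h'\le0$. Where $u>0>f$, clearly $h'<0$. Where $f>0$, convexity gives $\omega/f\ge1/u>1/(e^u-1)$, so $2f\omega/(1-e^{-u})$ is increasing there.

Consequently there is $x_*\in(0,1]$ with $h'\le0$ to the left of $x_*$ and $h'\ge0$ to its right. Being analytic on $[0,1)$ and not identically zero, $h'$ vanishes only on a null set. By \eqref{eq:f3}, Proposition~\ref{prop:kernel}(a) and Step~1,
\[
\av{f^3}<\xi(x_*)\int w\rho\,h'\le0 .\qedhere
\]
\end{proof}

\section{The global bifurcation diagram and the classification of minimisers}\label{sec:global}

We now assemble the prolate critical points into one curve, and then decide which of them are minimisers.

\subsection{The prolate branch}

\begin{proof}[Proof of Theorem~\ref{thm:branch}]
Write \eqref{eq:EL} as $\phi=b\K(e^\phi/\int e^\phi)$, for $\phi=u-\int u$ in the space of continuous functions of $x$ with mean zero. This equation is real-analytic. Its linearisation in $\phi$ is $\mathrm{Id}-T$ modulo constants, a Fredholm operator of index zero. Let $\mathcal N$ be the set of its prolate solutions $(\phi,b)$. By \eqref{eq:v}, $v\in C[0,1]$ depends continuously on the solution, so $\mathcal N$ is open in the set of all solutions.

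\emph{Local structure.} Where $\lambda(\rho)\ne1$, the linearisation is invertible by Proposition~\ref{prop:kernel}, and $\mathcal N$ is locally an analytic graph over $b$. Where $\lambda(\rho)=1$, the kernel is spanned by $f$. The derivative with respect to $b$ is transversal to the range, because $\av{fu}>0$. So $\mathcal N$ is locally an analytic curve, which we parametrise so that $\dot u=f$ and $\dot b=0$ at the given point. Differentiating \eqref{eq:EL} twice gives
\[
\ddot u=T(\ddot u+f^2)+\frac{\ddot b}{b}\,u+\text{const}.
\]
Pairing with $f$ and using Proposition~\ref{prop:skew}, we obtain
\[
\ddot b=-\,b\,\frac{\av{f^3}}{\av{fu}}>0 .
\]
Thus $\mathcal N$ is a one-dimensional analytic manifold on which every critical point of $b$ is a non-degenerate minimum. Each component is therefore an open arc containing at most one such point.

\emph{The ends of the arcs.} Along each end, $b$ is eventually monotone, with a limit in $[\frac7{12},\infty]$. By Proposition~\ref{prop:unique}, at most one end of $\mathcal N$ has $b\to\infty$.

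Consider an end with finite limit. By compactness of $\K$ it is precompact, and its accumulation points are solutions with $v\ge0$. By the local structure they do not lie in $\mathcal N$, so they are isotropic. Since \eqref{eq:v} implies $\min\rho\le1/b\le\max\rho$, the end converges to $(\phi,b)=(0,1)$.

At this point the kernel is spanned by $P_2(p_3)$. By the theorem on bifurcation from a simple eigenvalue \cite{CR}, the non-trivial solutions nearby form one curve $\phi=sP_2+O(s^2)$, which is the uniaxial branch of \cite{Vollmer}. They are prolate exactly for $s>0$. Hence at most one end of $\mathcal N$ has a finite limit.

\emph{Conclusion.} At $b=1$ the isotropic state is not a local minimiser, so by Proposition~\ref{prop:axial} the global minimisers are prolate. Thus $\mathcal N\neq\emptyset$. Having at most two ends, $\mathcal N$ is a single arc from $(0,1)$ to $b=\infty$. Near $(0,1)$ we have $S(\rho)=s/5+O(s^2)$, and \eqref{eq:virial} with $\V(P_2,P_2)=\frac1{35}$ gives $b=1-s/7+O(s^2)$. So $b$ has exactly one critical point on $\mathcal N$, a minimum with value $b_+\in(\frac7{12},1)$.

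We set $\tau_+=\tau_\star/b_+$, and let $\rho^N_\tau$ be the part of $\mathcal N$ beyond the turning point.
\end{proof}

The continuous function $\lambda$ on $\mathcal N$ equals $1$ only at the turning point. The family $\rho^N_\tau$ contains a global minimiser at $b=1$, so $\lambda<1$ along this family. On the other part of $\mathcal N$ we have $\lambda>1$. Indeed, testing $T$ with $P_2-\av{P_2}$ gives, for small $s>0$,
\[
\lambda\ge5b\,\big(\av{P_2^2}-\av{P_2}^2\big)=1+\frac s7+O(s^2).
\]

\subsection{Local and global minimisers}

\begin{prop}\label{prop:locmin}
A prolate critical point is a local minimiser if and only if $\lambda(\rho)<1$.
\end{prop}

\begin{proof}
If $\lambda(\rho)>1$, then $\rho$ is not stable. If $\lambda(\rho)=1$, then \eqref{eq:Taylor} with $z=\varepsilon\rho f$ and Proposition~\ref{prop:skew} show that $\rho$ is not a local minimiser.

Let $\lambda(\rho)<1$. The form $I$ is positive on functions that are odd under $p\mapsto-p$. We decompose the even functions into azimuthal Fourier modes $\pm m$. The mode $m=0$ is positive by assumption. For $m\ge1$, the operator $b\K(\rho\,\cdot)$ acts on profiles $\psi(p_3)$, $0<p_3<1$, as a compact self-adjoint operator $T_m$. By \eqref{eq:series}, its kernel is strictly positive.

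The operator $L=(p_1+ip_2)\partial_3-p_3(\partial_1+i\partial_2)$ commutes with $\K$, and $L^m\psi(p_3)=(p_1+ip_2)^m\partial_3^m\psi$. Applying $L^m$ to \eqref{eq:EL}, we obtain
\[
\psi^{[m]}:=(1-p_3^2)^{m/2}\,\partial_3^mu=T_m\Big((1-p_3^2)^{m/2}\,\frac{\partial_3^m\rho}{\rho}\Big).
\]
By Lemma~\ref{lem:pos}, all derivatives of $u$ with respect to $p_3$ are positive on $(0,1)$. Hence $\psi^{[m]}>0$, $T_1\psi^{[1]}=\psi^{[1]}$, and $T_m\psi^{[m]}<\psi^{[m]}$ for $m\ge2$. By the Perron--Frobenius theorem, the top eigenvalue of $T_1$ is $1$ and is simple, while that of $T_m$ is less than $1$ for $m\ge2$.

Thus $I\ge0$, and its kernel is the tangent space to the orbit of $\rho$ under rotations. As $\K$ is compact, $I(z)\ge c\int z^2$ on the $L^2$-orthogonal complement of this space, for some $c>0$.

Given a density $\tilde\rho$ uniformly close to $\rho$, choose a rotation $R$ minimising the $L^2$-norm of $z=\tilde\rho\circ R-\rho$. Then $z$ lies in that complement. It is also uniformly small, since $\rho\circ R-\rho$ is small in $L^2$ and the rotations of $\rho$ are equicontinuous. Now \eqref{eq:Taylor} gives $F_b(\tilde\rho)\ge F_b(\rho)$.
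\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
Part (a) follows from Propositions~\ref{prop:axial} and~\ref{prop:locmin}, the values of $\lambda$ along $\mathcal N$, and the statement about the isotropic state in Section~\ref{sec:setting}.

For (b), let $\Delta(b)$ be the value of $F_b$ along the family $\rho^N_\tau$, extended continuously to $b_+$, and recall that $F_b(1)=0$. We have $d\Delta/db=-\frac12\E(\rho^N_\tau)<0$. At $b=b_+$ the isotropic state is the only minimiser, so $\Delta(b_+)>0$. At $b=1$ it is not a minimiser, so $\Delta(1)<0$. Hence $\Delta$ has a unique zero $b_c\in(b_+,1)$, and (b) holds with $\tau_c=\tau_\star/b_c$.

For (c), differentiation of \eqref{eq:EL} along the family gives
\[
\partial_bu=b^{-1}\sum_{n\ge0}T^n(u-\av u).
\]
By Lemma~\ref{lem:cone}, this is a strictly increasing function of $x$. Hence $\partial_bS(\rho)=\av{P_2\,\partial_bu}>0$.
\end{proof}

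\section{Conclusion}\label{sec:concl}

Although the Onsager kernel admits many critical points without axial symmetry, its minimisers are arranged as in the Maier--Saupe model. There is a single uniaxial nematic family, an interval $(\tau_\star,\tau_+)$ in which both phases are locally stable, and one first-order transition inside this interval. The nematic family is the continuation, past a single turning point, of the branch that bifurcates at $\tau_\star$.

We have not classified the critical points that are neither isotropic nor prolate; by Proposition~\ref{prop:axial}, they are all unstable. Nor does the proof give closed expressions for $\tau_c$ and $\tau_+$.

\appendix

\section{The interaction operator on axially symmetric functions}\label{app:op}

\begin{proof}[Proof of Lemma~\ref{lem:op}]
(a) For $x<1$ and $y>0$, the random variables $Y_x$ and $Ay$ have the densities
\begin{equation}\label{eq:dens}
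y\mapsto\frac{2}{\pi(1-x)}\sqrt{\frac{(y-x)_+}{1-y}}\qquad\text{and}\qquad s\mapsto\frac{8}{\pi y^2}\sqrt{s\,(y-s)_+}\,.
\end{equation}
With respect to $w\,d\sigma=\sqrt s\,(1-s)\,ds$, the operator $\Pp$ therefore has the symmetric kernel
\[
\frac{16}{\pi^2(1-x)(1-s)}\int_{\max(x,s)}^1\frac{\sqrt{(y-x)(y-s)}}{y^2\sqrt{1-y}}\,dy .
\]
It also maps $x^n$ to a polynomial of degree $n$ with leading coefficient $\Ex A^n\,\Ex B^n$. This number equals $r_{2n+2}$, by \eqref{eq:r}. Hence the orthogonal polynomials for $w\,d\sigma$ are eigenfunctions of $\Pp$, with eigenvalues $r_{2n+2}$. These polynomials are $\frac{d}{dx}P_{2n+2}(\sqrt x)$. This proves $(\K\psi)'=\Pp\psi'$ for polynomials, and the general case follows by approximation in $C^1$.

The binomial theorem gives $(j+1)\Ex Y_x^j=\sum_i\alpha_i\gamma_{j-i}x^i$, which yields the first formula. The second follows from it, together with
\[
Dx^j=(2j+3)x^{j+1}-(2j+1)x^j,\qquad (2j+1)C_{j-1}=(2j+4)C_j,\qquad \gamma_{m-1}=2m\alpha_m .
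\]

(b) The density of $AY_x$ is bounded below on $[\frac14,\frac12]$, uniformly in $x$. So the Markov operator $\Q_h$ contracts oscillations by a fixed factor less than $1$, which gives the convergence.

Since $t\mapsto\sqrt{t_+}$ is log-concave, both kernels in \eqref{eq:dens} are totally positive of order two, that is, their ordered $2\times2$ minors are non-negative. By the Cauchy--Binet formula, so is their composition. The transition laws of $\Q_h$ thus have monotone likelihood ratios, and $\Q_h$ preserves non-decreasing functions.

(c) Let $\Pp_0$ be defined like $\Pp$, but with $B$ of law $\mathrm{Beta}(\frac12,\frac12)$. Then $\Pp_0x^j=C_j\sum_i\alpha_i\alpha_{j-i}x^i$, so $\B=(2x\partial_x+3)\Pp_0$ on polynomials. The kernel of $\Pp_0$ with respect to $w\,d\sigma$ is
\[
\frac{8}{\pi^2(1-s)}\int_{\max(x,s)}^1\frac{\sqrt{y-s}}{y^2\sqrt{(y-x)(1-y)}}\,dy .
\]
It is continuous across $x=s$, and its $x$-derivative has only a logarithmic singularity there. For $0<x<1$ we may therefore differentiate under the integral sign. We find that $\B$ has a kernel $\Gamma$ with respect to $w\,d\sigma$, and that
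\[
\Gamma(x,s)=\frac4\pi\,\Ex\bigg[\frac1{Y_s^2}\bigg(\frac{3}{(Y_s-x)^{1/2}}+\frac{x}{(Y_s-x)^{3/2}}\bigg)\bigg]\qquad\text{for }x<s .
\]
The kernel is symmetric, because $\int w\,\chi\,\B\psi=\int D\chi\;\K D\psi$. The displayed expression is at least $12/\pi$, increasing in $x$ and decreasing in $s$. By symmetry, $\Gamma(\cdot,s)$ increases on $(0,s)$ and decreases on $(s,1)$. Since $\Gamma>0$ and $\B1=3$, the operator extends boundedly to $C[0,1]$. All assertions follow, at the endpoints by continuity.
\end{proof}

\section{Estimates for the quadratic form}\label{app:V}

\begin{proof}[Proof of Lemma~\ref{lem:V}]
Let $S_l=S_l(\mu)=\int P_l(p_3)\mu$ for even $l\ge2$, so that $S=S_2$. The recurrence relations for Legendre polynomials give
\[
w\,\frac{dP_l}{dx}=\frac{l(l+1)}{2l+1}\bigg[\frac{l-1}{2l-1}P_{l-2}+\frac{2l+1}{(2l-1)(2l+3)}P_l-\frac{l+2}{2l+3}P_{l+2}\bigg].
\]
Inserting $\K\mu=\sum(2l+1)r_lS_lP_l$ and using \eqref{eq:r}, we obtain
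\[
\V(\mu,\mu)=\sum_{l=2,4,\dots}\big(M_lS_l^2-N_lS_lS_{l+2}\big),
\]
where
\[
M_l=\frac{l(l+1)(2l+1)}{2(2l-1)(2l+3)}\,r_l,\qquad N_l=\frac{3(l+1)(l^2+3l+1)}{2(2l+3)(l+4)}\,r_l .
\]
In particular $M_2=\frac57$, $N_2=\frac{33}{28}$, $M_4=\frac{45}{308}$, and
\[
\frac{M_{l+2}}{N_l}=\frac{(l-1)(l+3)(2l+5)}{3(l^2+3l+1)(2l+7)}<\frac13 .
\]

The Laplace--Beltrami operator maps $x^{n+1}$ to $-(2n+2)Dx^n$. The classical formula for the moments of $P_l$ therefore gives
\[
S_l(Dx^n)=\frac{l(l+1)}{(2n+2)(2n+3)}\prod_{0\le i<l/2}\frac{2n+2-2i}{2n+5+2i}.
\]
For $\Pi\in\C$, the sequence $S_l/(l(l+1))$ is thus non-negative and non-increasing. For $l\ge4$ this gives $S_{l+2}\le\frac{21}{10}S_l$, and hence $M_{l+2}S_{l+2}^2\le N_lS_lS_{l+2}$. We may assume that $\Pi\ne0$. With $d=S_4/S_2$, we conclude that
\[
\V(\mu,\mu)\le\Phi(d)\,S_2^2,\qquad \Phi(d)=\frac57-\frac{33}{28}\,d+\frac{45}{308}\,d^2 .
\]

The number $d$ is the average of the numbers $d_n$ with weights $\Pi_nS_2(Dx^n)$, where
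\[
d_n=\frac{20n}{3(2n+7)}\in\Big[0,\frac{10}3\Big),\qquad S_2(Dx^n)=\frac{6}{(2n+3)(2n+5)} .
\]
The function $\Phi$ decreases on $[0,\frac{10}3]$, which proves (a). If $\Pi_0=0$, then $d\ge d_1=\frac{20}{27}$, and $\Phi(\frac{20}{27})=-0.078\ldots<-\frac1{14}$. This proves (b).

If $\V(\mu,\mu)>0$, then $d<\frac23$, because $\Phi(\frac23)<0$. Moreover,
\[
\frac{\B x^n(0)}{\frac{15}2S_2(Dx^n)}=\frac{(2n+3)(2n+5)}{15}\,C_n\alpha_n\ \ge\ \frac{7(4-n)}{4(2n+7)}=1-\frac9{16}d_n .
\]
Indeed, for $n=0,1,2,3$ the left-hand side is $1,\frac7{12},\frac{63}{128},\frac{231}{512}$ and the right-hand side is $1,\frac7{12},\frac7{22},\frac7{52}$. For $n\ge4$ the right-hand side is not positive. Averaging gives $\B\Pi(0)\ge\frac{15}2(1-\frac9{16}d)S_2$, and (c) follows.
\end{proof}

\section{An estimate for the density on the equator}\label{app:Z}

\begin{proof}[Proof of Lemma~\ref{lem:Z}]
We have $\beta>0$, since $\ln Z>1-1/Z$. Also $\rho_0+\rho_1+\rho_2\ge(1+v_0+v_0^2/2)/Z$. We may therefore assume that
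\begin{equation}\label{eq:Zlarge}
Z\ge1+v_0+\frac{v_0^2}{2}.
\end{equation}
By Lemma~\ref{lem:pos}, $v\le v_0\sum\alpha_ix^i=v_0(1-x)^{-1/2}$. Hence
\[
Z=\int e^{u-u_0}\le J(v_0),\qquad J(s):=\int_0^1\exp\Big(2s\big(1-\sqrt{1-z^2}\big)\Big)\,dz .
\]
The integrand is convex in $z$, so the trapezoidal rule with nodes $0,\frac35,\frac45,\frac{24}{25},1$ gives an upper bound:
\[
J(2)\le0.3+0.4\,e^{0.8}+0.18\,e^{1.6}+0.1\,e^{2.88}+0.02\,e^{4}<4.96 .
\]
The function $(J(s)-1)/s$ is convex for $s\ge0$, being a power series with positive coefficients. It equals $2-\frac\pi2<1$ at $s=0$, and it is less than $2$ at $s=2$. Thus $J(s)<1+s+s^2/2$ for $0<s\le2$.

Now \eqref{eq:Zlarge} forces $v_0>2$ and $Z>5$, so
\[
2\beta+\rho_0+\rho_1+\rho_2>\frac43\Big(1-\frac1{\ln Z}\Big)+\frac5Z .
\]
The right-hand side exceeds $1$ if and only if $\ln Z-4Z/(Z+15)>0$. This function is positive at $Z=5$, and its derivative is $(Z-15)^2/\big(Z(Z+15)^2\big)\ge0$.
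\end{proof}

\end{document}
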